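\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}
\def\ZZ{{\mathbf Z}}
\def\QQ{{\mathbf Q}}
\def\FF{{\mathbf F}}
\def\PP{{\mathbf P}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\cG{{\mathcal G}}
\def\gm{{\mathfrak m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Td}{Td}

\begin{document}

\title{Zero-cycles on $p$-adic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kato and Kuzumaki conjectured that a form of degree $d$ in more than $d^2$ variables over a $p$-adic field defines a hypersurface of index one. We prove this for every $d$ prime to $p$, and we show for arbitrary $d$ that the index is a power of $p$. More precisely, for each prime $\ell\neq p$ we determine the exact number of variables which forces a system of forms to have a zero in an extension of degree prime to $\ell$. For $\ell=p$ we obtain the same result assuming the existence of regular models. As an application, we bound the index of a Brauer class of period prime to $p$ over any finitely generated extension of $\QQ_p$. The method is to pass to auxiliary data over the residue field and to compute Euler characteristics there modulo $\ell$.
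\end{abstract}

\maketitle

\section{Introduction}

Artin conjectured that a form of degree $d$ in $N>d^2$ variables over a $p$-adic field has a nontrivial zero. Ax and Kochen \cite{AK} proved this over $\QQ_p$ for $p$ large with respect to $d$, and Cohen \cite{Cohen} reproved their theorem by what is now called cell decomposition. The conjecture itself fails, by Terjanian \cite{Ter}, and it fails for every exponent in place of $2$, by Arkhipov and Karatsuba \cite{ArK}. In 1986 Kato and Kuzumaki \cite{KK} proposed a corrected statement, known as property $C_2^0$: the hypersurface should carry a zero-cycle of degree one. Equivalently, its \emph{index}, the greatest common divisor of the degrees of its closed points, should be one. They proved this for prime $d$. The analogue for systems of quadratic forms follows from work of Heath-Brown \cite{HB}, see Leep \cite{Leep}, and the companion property $C_1^1$ was established by Wittenberg \cite{Wit}. For composite $d$ we know of no earlier result on $C_2^0$ beyond the large primes covered by the Ax--Kochen principle.

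Our point of view has some resemblance to that of the paper \cite{CL} of Cluckers and Loeser. There, a set in a Henselian field is presented as a family of balls with centers, indexed by auxiliary variables of residual and valuative nature, and its Euler characteristic is read off from the index set. Mixed characteristic and unbounded ramification are both allowed. We also work with auxiliary variables over the residue field. In mixed characteristic the equations in the auxiliary variables involve $p$-th roots. Clearing the roots destroys all control on the degrees, so that the Chevalley--Warning theorem is of no help. However, the degrees are only multiplied by powers of $p$, and this does no harm to an Euler characteristic argument modulo a prime $\ell\neq p$.

We prove that $N>d^2$ forces the index to be a power of $p$. This settles the conjecture of Kato and Kuzumaki over every $p$-adic field in every degree prime to $p$, for systems of forms as well as for single forms. In fact we prove two finer statements. Write $d_\ell$ for the largest power of $\ell$ dividing $d$, where $\ell\neq p$. If $N>d\,d_\ell$, there is a zero in an \emph{unramified} extension of degree prime to $\ell$. If only $N>d_\ell^2$, there is still a zero in some extension of degree prime to $\ell$, and this bound is optimal. We do not prove the full conjecture unconditionally: when $p$ divides $d$, we remove the factor $p$ from the index only by assuming that certain smooth varieties have regular projective models. Thus the full conjecture is a consequence of resolution of singularities in mixed characteristic.

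The paper is arranged as follows. Section \ref{sind} contains conventions and two criteria for the existence of zeros. Section \ref{sballs} treats unramified extensions by means of a family of balls with Teichm\"uller centers. In section \ref{sgenus} we study a genus of height two and show that it obstructs divisibility of the index by $\ell$. The optimal bound, and the conjecture in degrees prime to $p$, are deduced in section \ref{ssharp}. Section \ref{sfun} is about function fields. We end by comparing our arguments with earlier ones and by describing what is missing at the prime $p$.

\section{Index and approximate zeros}\label{sind}

\subsection{Conventions}
Throughout, $K$ is a finite extension of $\QQ_p$ with valuation ring $\cO$, uniformizer $\pi$ and residue field $k$. The valuation $\ord$ is normalized by $\ord\pi=1$ and is extended to an algebraic closure $\overline K$. A vector over $\overline K$ is \emph{primitive} if the minimum of the valuations of its coordinates is $0$. The letter $\ell$ denotes a prime, and $d_\ell$ is the largest power of $\ell$ dividing the integer $d$.

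By a \emph{system} we mean a tuple $F=(F_1,\ldots,F_r)$ of forms in $N$ variables, of degrees $d_1,\ldots,d_r\geq1$, with $r\geq 1$. A \emph{zero} of $F$ is a nonzero vector at which all the $F_i$ vanish. We write $X_F\subset\PP^{N-1}$ for the scheme defined by $F$. The index $\ind(X)$ of a scheme $X$ of finite type over a field is the greatest common divisor of the degrees of its closed points, and is $0$ if $X$ is empty. A field is $C_i$ if every form of degree $d$ in more than $d^i$ variables over it has a zero.

\subsection{Two infinite extensions}\label{sylow}
Let $U_\ell$ be the union of the finite unramified extensions of $K$ of degree prime to $\ell$. Let $S_\ell$ be the fixed field of a Sylow pro-$\ell$ subgroup of ${\rm Gal}(\overline K/K)$. It is Henselian, with unbounded ramification. For $X$ of finite type over $K$ one has
\begin{equation}\label{esylow}
X(S_\ell)\neq\varnothing\quad\Longleftrightarrow\quad \ell\nmid\ind(X).
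\end{equation}
Indeed, the finite subextensions of $S_\ell/K$ have degree prime to $\ell$. Conversely, a pro-$\ell$ group acting on a finite set of cardinality prime to $\ell$ has a fixed point.

\subsection{Two criteria}
The first criterion is a known form of Greenberg's approximation theorem, see Moret-Bailly \cite{MB}. We include the proof by ultrapowers, which goes back to \cite{BDLD}.

\begin{lem}\label{approx}
Let $L$ be an algebraic extension of $K$ and let $F$ be a system over $\cO$. Suppose that for each integer $c\geq1$ there is a primitive $x_c\in L^N$ with $\ord F_i(x_c)\geq c$ for all $i$. Then $F$ has a zero over $L$.
\end{lem}

\begin{proof}
Let $L^*$ be a nonprincipal ultrapower of $L$ indexed by the integers $c$, with valuation ring $\cO^*$. The ring $V=\cO^*[1/p]$ is a coarsening of $\cO^*$, hence is a Henselian valuation ring. It contains the field $L$, and its maximal ideal is $\bigcap_j p^j\cO^*$. The sequence $(x_c)$ defines a vector $x\in V^N$ with a unit coordinate, and all $F_i(x)$ lie in the maximal ideal. So $F$ has a zero over the residue field of $V$.

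This residue field has characteristic zero. By Hensel's lemma, a maximal subfield of $V$ containing $L$ therefore maps isomorphically onto it. Hence $F$ has a zero over $L^*$, and so over $L$ by \L o\'s's theorem.
\end{proof}

The second criterion will replace the Chevalley--Warning theorem. The first half of its proof is the d\'evissage used in \cite{ELW} and \cite{Wit}.

\begin{lem}\label{finite}
Let $\Phi_1,\ldots,\Phi_s$ be forms over $k$, possibly zero, of degrees $e_1,\ldots,e_s\geq1$ in $n$ variables. If $n>\sum_j(e_j)_\ell$, then they have a common nontrivial zero over an extension of $k$ of degree prime to $\ell$.
\end{lem}

\begin{proof}
Let $Y\subset\PP^{n-1}_k$ be the scheme they define, and suppose that $\ell$ divides $\ind(Y)$. We first show that $\ell$ divides $\chi(Y,\cG)$ for every coherent sheaf $\cG$ on $Y$.

By induction on the dimension of the support, the Grothendieck group of coherent sheaves on $Y$ is generated by the direct images of the sheaves $\cO_Z$, where $Z$ is the normalization of an integral closed subscheme. Such a $Z$ is geometrically integral over the finite field $k_Z=H^0(Z,\cO_Z)$. By the Lang--Weil estimates \cite{LW}, it has a point over every sufficiently large finite extension of $k_Z$, in particular over one of degree prime to $\ell$. Hence $\ell$ divides $[k_Z:k]$. The groups $H^i(Z,\cO_Z)$ are vector spaces over $k_Z$, and our assertion follows.

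Now $K_0(\PP^{n-1}_k)=\ZZ[h]/(h^n)$ with $h=1-[\cO(-1)]$, and $h^{n-1}$ is the class of a rational point. The Koszul complex of the $\Phi_j$ has class
$$
\kappa=\prod_j\big(1-(1-h)^{e_j}\big).
$$
Its cohomology sheaves are coherent sheaves on $Y$. Thus $\ell$ divides $\chi(\kappa\gamma)$ for every $\gamma\in K_0(\PP^{n-1}_k)$.

In $\FF_\ell[h]/(h^n)$, the element $1-(1-h)^e$ is $h^{e_\ell}$ times a unit. Since $\sum_j(e_j)_\ell\leq n-1$, there is $\gamma$ with $\kappa\gamma\equiv h^{n-1}$ modulo $\ell$. Then $\chi(\kappa\gamma)\equiv1$ modulo $\ell$, which is a contradiction.
\end{proof}

\section{Balls with Teichm\"uller centers}\label{sballs}

The aim of this section is the following statement.

\begin{theorem}\label{unram}
Let $\ell\neq p$ and let $F$ be a system over $K$ with
$$
N>\sum_{i=1}^r d_i\,(d_i)_\ell .
$$
Then $F$ has a zero over an unramified extension of $K$ of degree prime to $\ell$. In particular, the field $U_\ell$ is $C_2$.
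\end{theorem}

\subsection{The family of balls}
For a perfect $k$-algebra $R$, put $W_\cO(R)=W(R)\otimes_{W(k)}\cO$, with $W$ the ring of Witt vectors. The ring $W_\cO(R)$ is $\pi$-adically complete, has no $\pi$-torsion, and reduces to $R$ modulo $\pi$. So each of its elements has a unique expansion $\sum_{s\geq0}[a_s]\pi^s$, with $a_s\in R$ and $[\,\cdot\,]$ the multiplicative Teichm\"uller map, cf.~\cite[Chapter II]{Serre}. The expansion is functorial in $R$. If $k_1/k$ is finite, then $W_\cO(k_1)$ is the valuation ring $\cO_1$ of the corresponding unramified extension of $K$.

Fix $m\geq1$, and take $Nm$ auxiliary variables $\xi=(\xi_{j,s})$, with $1\leq j\leq N$ and $0\leq s<m$. Put
$$
x(\xi)=\Big(\sum_{s=0}^{m-1}[\xi_{j,s}]\pi^s\Big)_{1\leq j\leq N}.
$$
As $\xi$ runs over $k_1^{Nm}$, the balls $x(\xi)+\pi^m\cO_1^N$ partition $\cO_1^N$. The next lemma, essentially due to Lang \cite{Lang}, translates a condition on the center $x(\xi)$ into equations in $\xi$.

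\begin{lem}\label{digits}
Let $G$ be a form of degree $d\geq 1$ over $\cO$ in $N$ variables, and let $M\geq1$. There are an integer $a\geq0$ and forms $\Phi_0,\ldots,\Phi_{M-1}\in k[\xi]$ of degree $dp^a$ such that, for every finite $k_1/k$ and every $\xi\in k_1^{Nm}$,
$$
\ord G(x(\xi))\geq M\quad\Longleftrightarrow\quad\Phi_0(\xi)=\cdots=\Phi_{M-1}(\xi)=0 .
$$
\end{lem}

\begin{proof}
Let $R=k[\xi^{1/p^\infty}]$ and expand $G(x(\xi))=\sum_s[\Psi_s]\pi^s$ in $W_\cO(R)$. For a new variable $\lambda$ one has $x(\lambda\xi)=[\lambda]x(\xi)$ over $R[\lambda^{1/p^\infty}]$. Hence
$$
\sum_s[\Psi_s(\lambda\xi)]\pi^s=\sum_s[\lambda^d\Psi_s(\xi)]\pi^s .
$$
By uniqueness, each $\Psi_s$ is homogeneous of degree $d$. Choose $a$ such that $\Phi_s=\Psi_s^{p^a}$ lies in $k[\xi]$ for all $s<M$. The equivalence follows from functoriality of the expansion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unram}]
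We may assume that $F$ has coefficients in $\cO$. Fix $c\geq1$, take $m\geq c\sum_i(d_i)_\ell$, and set $M_i=d_i(m-1)+c$. Lemma \ref{digits}, applied to $F_i$ and $M_i$, gives $M_i$ forms in the $Nm$ variables $\xi$. As $\ell\neq p$, the $\ell$-part of their degree is $(d_i)_\ell$. Moreover
$$
\sum_iM_i\,(d_i)_\ell\leq(m-1)(N-1)+m<Nm .
$$
By Lemma \ref{finite}, all these forms vanish at some $\xi\neq0$ over an extension of $k$ of degree prime to $\ell$.

The center $x(\xi)$ lies in $U_\ell^N$. Since $\xi\neq0$, it equals $\pi^jx_c$ with $x_c$ primitive and $j\leq m-1$. Therefore
$$
\ord F_i(x_c)\geq M_i-d_ij\geq c
$$
for all $i$. Lemma \ref{approx} now gives a zero over $U_\ell$.

For the last assertion, a form over $U_\ell$ is defined over a finite subextension, and replacing $K$ by this subextension does not change $U_\ell$. It remains to note that $d\,d_\ell\leq d^2$.
\end{proof}

\section{A genus of height two}\label{sgenus}

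To reach the optimal bound we must allow ramified extensions. The auxiliary data now consist of the components of the special fiber of a model, together with their multiplicities.

\subsection{The genus}\label{genus}
Put $\Lambda=\ZZ_\ell[[u]]$ and $\gm=(\ell,u)$. We fix a formal group law $\oplus$ over $\Lambda$ whose multiplication by $\ell$ satisfies
\begin{equation}\label{height}
[\ell](z)\equiv uz^\ell \bmod(\ell,z^{\ell+1}),\qquad
[\ell](z)\equiv z^{\ell^2}\bmod(\gm,z^{\ell^2+1}).
\end{equation}
One can take the $\ell$-typical law with Araki parameters $v_1=u$, $v_2=1$ and $v_i=0$ for $i>2$, see \cite[Appendix A2]{Rav}. In the rest of the paper, $\exp$ and $\log$ denote the exponential and the logarithm of $\oplus$. They have coefficients in $\Lambda[1/\ell]$, and $\exp(y)=y+\cdots$.

Let $\Td$ be the multiplicative characteristic class attached to the series $y/\exp(y)$. For a line bundle $L$, put $e(L)=\exp(c_1(L))$, so that $e(L\otimes L')=e(L)\oplus e(L')$. If $Z$ is a projective local complete intersection over a field, with virtual tangent bundle $T_Z$, set
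$$
\varphi(Z)=\deg\big(\Td(T_Z)\cap[Z]\big)\in\Lambda[1/\ell].
$$
This does not change under extension of the base field. By a \emph{regular model} of a smooth projective $K$-variety we mean a regular scheme, flat and projective over $\cO$, having that variety as generic fiber.

\begin{theorem}\label{obstruction}
Let $X$ be a smooth projective variety over $K$ such that $\ell$ divides $\ind(X)$. Suppose that $\ell\neq p$, or that $X$ has a regular model. Then $\varphi(X)\in\gm$.
\end{theorem}

The proof comes after three lemmas. The first two are standard.

\begin{lem}\label{integral}
Let $Z$ be a projective local complete intersection over a field, and let $L_1,\ldots,L_s$ be line bundles on $Z$, with $s\geq0$. Then
$$
\deg\big(e(L_1)\cdots e(L_s)\Td(T_Z)\cap[Z]\big)\in\Lambda .
$$
\end{lem}

\begin{proof}
We may assume that the field is algebraically closed and that $Z$ is equidimensional. Let first $s=0$. By Riemann--Roch \cite[Corollary 18.3.1]{Ful}, the number $\deg({\rm ch}(E)\,{\rm td}(T_Z)\cap[Z])$ is an integer whenever $E$ is an integral polynomial in the exterior powers of $T_Z$. Here ${\rm td}$ is the usual Todd class. The Hattori--Stong theorem \cite{Hat}, \cite{Sto} says that a collection of Chern numbers with this property is that of a stably almost complex manifold. By Quillen's theorem, the genus attached to $y/\exp(y)$ is the homomorphism from the complex cobordism ring which classifies $\oplus$, see \cite[Section 4.1]{Rav}. So it takes values in $\Lambda$.

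If the $L_j$ are very ample, general sections cut out a local complete intersection $Z'\subset Z$, possibly empty, with $T_{Z'}=T_Z-\sum_jL_j$. The degree in question is then $\varphi(Z')$. In general, each $L_j$ is a quotient $L'_j\otimes(L''_j)^{-1}$ of very ample bundles, and $e(L_j)$ is a power series over $\Lambda$ in $e(L_j')$ and $e(L_j'')$.
\end{proof}

Let $\cO'$ be the unramified extension of $\cO$ of degree $\ell$, let $k'$ be its residue field, and let $\sigma$ generate its Galois group. For a model $\cX$ we write $\cX'=\cX\otimes_\cO\cO'$. It is regular if $\cX$ is.

\begin{lem}\label{norm}
Let $\cX$ be a regular model of $X$, and suppose that $\ell$ divides $\ind(X)$. Then there is an effective divisor $A$ supported on the special fiber of $\cX'$ such that
$$
{\rm div}(\pi)=A+\sigma A+\cdots+\sigma^{\ell-1}A .
$$
\end{lem}

\begin{proof}
Let $D$ be a component of the special fiber of $\cX$, of multiplicity $m$. Let $f$ be the degree over $k$ of the algebraic closure of $k$ in $k(D)$. We claim that $\ell$ divides $mf$.

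Suppose not. By the Lang--Weil estimates, $D$ has a regular closed point $y$, lying on no other component, of degree prime to $\ell$. Choose regular parameters $t_0,\ldots,t_n$ of $\cO_{\cX,y}$ such that $t_0$ defines $D$. Then $\pi$ is $t_0^m$ times a unit. The quotient by $(t_1,\ldots,t_n)$ is a discrete valuation ring, finite over $\cO$ since $\cO$ is Henselian. It has ramification index $m$ and residue field $k(y)$. It yields a closed point of $X$ of degree $m[k(y):k]$, which is prime to $\ell$. This contradiction proves the claim.

If $\ell$ divides $f$, then $D\otimes_kk'$ has $\ell$ components, permuted cyclically by $\sigma$. We put one of them in $A$, with multiplicity $m$. Otherwise $\ell$ divides $m$, and we put $D\otimes_kk'$ in $A$, with multiplicity $m/\ell$.
\end{proof}

\subsection{Intersection numbers on the special fiber}
Let $\cX$ be a regular model of $X$, of pure relative dimension $n$. On $\cX'$, write ${\rm div}(\pi)=\sum_Dm_DD$, where $D$ runs over the reduced irreducible components of the special fiber. Take one variable $z_D$ for each $D$, and let $J$ be the ideal they generate in $\Lambda[[(z_D)_D]]$. The automorphism $\sigma$ acts by permuting the variables. Put
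$$
S=\bigoplus_D\,[m_D](z_D)\in J ,
$$
the sum being taken for the formal group law.

\begin{lem}\label{tau}
There is a $\Lambda$-linear map $\tau:J\to\Lambda$ such that
\begin{enumerate}
\item $\tau(J^{n+2})=0$ and $\tau\circ\sigma=\tau$;
\item $\tau(SJ)=0$;
\item $\tau(S)=\varphi(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Embed $\cX$ in a projective space $P$ over $\cO$. The embedding is regular, as both schemes are regular. Let $T$ be the pullback to $\cX'$ of $T_{P/\cO}-N_{\cX/P}$. Put
$$
w=\Td(T),\qquad b_D=c_1(\cO_{\cX'}(D)),\qquad y_D=\log z_D .
$$
Let $J'$ be the ideal of series without constant term in $\Lambda[1/\ell][[(y_D)_D]]$. It contains $J$. For a multi-index $\alpha\neq0$, choose $D$ with $\alpha_D>0$ and set
$$
\tau(y^\alpha)=\deg\big(w\,b^{\alpha-1_D}\cap[D]\big),
$$
where $1_D$ is the multi-index of $y_D$ and degrees are taken over $k'$. The result does not depend on $D$: for $C\neq D$, both $b_C\cap[D]$ and $b_D\cap[C]$ are represented by the cycle of the scheme $C\cap D$. It is zero if $|\alpha|>n+1$. So $\tau$ extends to a linear map $J'\to\Lambda[1/\ell]$ which ignores all terms of degree $>n+1$. Since $\sigma$ preserves $T$ and degrees over $k'$, we obtain (1).

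Let us check that $\tau(J)\subset\Lambda$. Each $D$ is a Cartier divisor in a regular scheme, hence a local complete intersection over $k'$. Compute the normal bundle of $D$ in $P_{\cO'}$ once through $\cX'$ and once through $P_{k'}$. This gives
$$
T_D=T|_D-\cO_{\cX'}(D)|_D+1,\qquad\text{so}\qquad \Td(T_D)=w\,\frac{\exp(b_D)}{b_D}.
$$
If $\alpha_D>0$, then $z^\alpha=z^{\alpha-1_D}\cdot(\exp(y_D)/y_D)\cdot y_D$. Therefore
$$
\tau(z^\alpha)=\deg\Big(\prod_Ce(\cO_{\cX'}(C))^{(\alpha-1_D)_C}\,\Td(T_D)\cap[D]\Big),
$$
and this lies in $\Lambda$ by Lemma \ref{integral}.

Finally, put $s=\sum_Dm_Dy_D$. Then $S=\exp(s)$ belongs to $s+sJ'$. The divisor of $\pi$ is principal, so $\sum_Dm_Db_D=0$, whence $\tau(sJ')=0$. This proves (2) and shows that
$$
\tau(S)=\tau(s)=\deg\big(w\cap[\cX'_{k'}]\big).
$$
Intersection numbers of Chern classes are preserved by specialization in a flat projective family \cite[Section 20.3]{Ful}. The restriction of $T$ to the generic fiber is its tangent bundle, and (3) follows.
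\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
We may assume that $X$ is connected.

\medskip\noindent
\textbf{Case 1. $X$ has a regular model.}
Write the divisor of Lemma \ref{norm} as $A=\sum_Dn_DD$. Put $a_0=\bigoplus_D[n_D](z_D)$ and $a_i=\sigma^ia_0$. Then
$$
S=a_0\oplus\cdots\oplus a_{\ell-1},
$$
and the product $q=a_0\cdots a_{\ell-1}\in J$ is fixed by $\sigma$.

The series $t_0\oplus\cdots\oplus t_{\ell-1}$ is invariant under cyclic permutation of its variables. Since $\ell$ is prime, each monomial either is a power of $t_0\cdots t_{\ell-1}$ or has an orbit of length $\ell$. So this series is the sum of a series $\sum_{i\geq1}u_i(t_0\cdots t_{\ell-1})^i$, with $u_i\in\Lambda$, and of the $\ell$ cyclic translates of another series over $\Lambda$ without constant term. Setting all variables equal to $z$ gives
$$
[\ell](z)\equiv\sum_{i\geq1}u_iz^{\ell i}\bmod\ell .
$$
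Thus $u_1\equiv u$ modulo $\ell$, by (\ref{height}). Setting $t_i=a_i$ instead gives
$$
S=\sum_{i\geq1}u_iq^i+\sum_{i=0}^{\ell-1}\sigma^ig
$$
for some $g\in J$.

For $j\geq1$, let $\theta_j\in\FF_\ell[[u]]$ be the reduction of $\tau(q^j)$ modulo $\ell$. By Lemma \ref{tau}(1), $\theta_j=0$ for large $j$, and
\begin{equation}\label{rec}
\tau(Sq^j)\equiv\sum_{i\geq1}u_i\theta_{i+j}\bmod\ell\qquad\text{for all }j\geq0 .
\end{equation}
For $j\geq1$ the left side vanishes, by Lemma \ref{tau}(2). Suppose that $\theta_j\neq0$ for some $j\geq2$, and take the largest such $j$. Then (\ref{rec}) for $j-1$ reads $u\theta_j=0$, which is impossible in the domain $\FF_\ell[[u]]$. So $\theta_j=0$ for all $j\geq2$. Now Lemma \ref{tau}(3) and (\ref{rec}) for $j=0$ give $\varphi(X)\equiv u\theta_1$ modulo $\ell$. Hence $\varphi(X)\in\gm$.

\medskip\noindent
\textbf{Case 2. $\ell\neq p$.}
We argue by induction on $\dim X$. Note that $\ell$ divides the index of any $K$-variety which maps to $X$.

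Gabber's theorem \cite[Theorem 2.4]{IT} states that an integral scheme which is flat and projective over $\cO$ is the image of a regular integral scheme under a projective, generically finite morphism of degree prime to $\ell$. Apply it to the closure of $X$ in a projective space over $\cO$. We obtain a smooth projective $K$-variety $\widetilde X$ having a regular model, and a generically finite morphism $\widetilde X\to X$ of degree $\delta$ prime to $\ell$. By Case 1, $\varphi(\widetilde X)\in\gm$.

As $K$ has characteristic zero, the generalized degree formula of Levine and Morel \cite[Theorem 4.4.7]{LM} applies. After pushing forward to the point, it gives a relation
$$
[\widetilde X]-\delta[X]=\sum_j\omega_j[Z_j]
$$
in the algebraic cobordism ring $\Omega_*(K)$. Here $\omega_j\in\Omega_*(K)$, and the $Z_j$ are smooth projective varieties of dimension less than $\dim X$ which map to $X$. Chern numbers factor through $\Omega_*(K)$, and this ring is generated by smooth projective varieties. So $\varphi$ defines a ring homomorphism $\Omega_*(K)\to\Lambda$. By induction, $\varphi(Z_j)\in\gm$ for all $j$. Since $\delta$ is a unit of $\Lambda$, we conclude that $\varphi(X)\in\gm$.
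\end{proof}

\section{The conjecture of Kato and Kuzumaki}\label{ssharp}

We come to the main theorem of the paper.

\begin{theorem}\label{main}
Let $F$ be a system over $K$. Put $\nu=\sum_{i=1}^r(d_i)_\ell^2$ and suppose that $N>\nu$.
\begin{enumerate}
\item If $\ell\neq p$, then $\ell$ does not divide $\ind(X_F)$.
\item The same holds for $\ell=p$, provided that every smooth complete intersection of degrees $d_1,\ldots,d_r$ in $\PP^\nu_K$ has a regular model.
\end{enumerate}
On the other hand, for every $\ell$ and all $d_1,\ldots,d_r$, there is a system in exactly $\nu$ variables whose index is divisible by $\ell$.
\end{theorem}

\begin{proof}
By setting some variables equal to zero, we may assume that $N=\nu+1$.

Suppose first that $X=X_F$ is a smooth complete intersection of codimension $r$. Put $h=e(\cO(1))$ on $\PP^\nu$, so that $e(\cO(d))=[d](h)$. By adjunction,
$$
\varphi(X)=\deg\Big(\prod_i[d_i](h)\,\Td(T_{\PP^\nu})\cap[\PP^\nu]\Big).
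$$
By (\ref{height}), the reduction of the series $[d](z)$ modulo $\gm$ has order exactly $d_\ell^2$ in $z$. Hence, in the series $\prod_i[d_i](z)$, the coefficients of $z^j$ for $j<\nu$ lie in $\gm$, and the coefficient of $z^\nu$ is a unit. The degree of $h^j\Td(T_{\PP^\nu})\cap[\PP^\nu]$ lies in $\Lambda$ by Lemma \ref{integral}. It is $1$ for $j=\nu$ and $0$ for $j>\nu$. So $\varphi(X)$ is a unit, and Theorem \ref{obstruction} shows that $\ell\nmid\ind(X)$.

Now let $F$ be arbitrary, with coefficients in $\cO$. Since $r\leq\nu$, the systems defining a smooth complete intersection of codimension $r$ form a nonempty Zariski open set. So for each $c\geq1$ there is such a system over $\cO$ which is congruent to $F$ modulo $\pi^c$. By the previous case and (\ref{esylow}), it has a primitive zero $x_c$ over $S_\ell$. Then $\ord F_i(x_c)\geq c$ for all $i$. Lemma \ref{approx} and (\ref{esylow}) give (1) and (2).

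For the last assertion, choose central division algebras $\Delta_i$ over $K$ of degrees $(d_i)_\ell$. On $\prod_i\Delta_i\simeq K^\nu$, let $F_i$ be the reduced norm of the $i$-th factor, raised to the power $d_i/(d_i)_\ell$. Each $\Delta_i$ remains a division algebra over any extension of degree prime to $\ell$. So $F$ has no zero over such an extension.
\end{proof}

\begin{cor}\label{kk}
Let $F$ be a system over $K$ with $N>\sum_id_i^2$. Then $\ind(X_F)$ is a power of $p$. If no $d_i$ is divisible by $p$, then $X_F$ has a zero-cycle of degree one.
\end{cor}

\begin{proof}
Apply Theorem \ref{main}(1) to all $\ell\neq p$. If no $d_i$ is divisible by $p$, then $\nu=r$ for $\ell=p$. The complete intersections in Theorem \ref{main}(2) are then finite and \'etale over $K$, and the normalization of $\cO$ provides regular models.
\end{proof}

\begin{remark}
Theorem \ref{main} gives more than was conjectured. Let $d>1$ be prime to $p$, and let $Q$ be the largest prime power dividing $d$. Then all hypersurfaces of degree $d$ in $\PP^{N-1}_K$ have index one if and only if $N>Q^2$. For sextic forms over $\QQ_5$, for instance, the threshold is $10$ variables rather than $37$.
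\end{remark}

\section{Function fields}\label{sfun}

Unlike the existence of zero-cycles of degree one, the $C_2$ property of Theorem \ref{unram} passes directly to function fields.

\begin{theorem}\label{fun}
Let $E$ be a finitely generated extension of $K$ of transcendence degree $m$.
\begin{enumerate}
\item A hypersurface of degree $d$ in $\PP^{N-1}_E$ with $N>d^{m+2}$ has index a power of $p$. Its index is one if $p\nmid d$.
\item Let $\ell\neq p$. For every $\alpha\in{\rm Br}(E)$ whose period is a power of $\ell$,
$$
\ind(\alpha)\ \text{ divides }\ \per(\alpha)^{\ell^{m+1}-1}.
$$
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\ell\neq p$, and let $E'$ be a compositum of $E$ and $U_\ell$. By the theorem of Lang and Nagata \cite{Lang}, \cite{Nag}, an extension of transcendence degree $m$ of a $C_i$ field is $C_{i+m}$. So $E'$ is $C_{m+2}$, by Theorem \ref{unram}. Since $U_\ell/K$ is Galois, $E'$ is a union of finite extensions of $E$ of degree prime to $\ell$. This gives the first part of (1). For the second part, intersection with a line shows that the index divides $d$.

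The field $E'$ contains the $\ell$-th roots of unity, as they generate an unramified extension of $K$ of degree dividing $\ell-1$. Matzri \cite{Mat} proved that over a $C_i$ field containing a primitive $\ell$-th root of unity, every Brauer class of period $\ell$ is a sum of at most $\ell^{i-1}-1$ symbols of degree $\ell$. The index of a class of $\ell$-power period does not change in an extension of degree prime to $\ell$. This proves (2) for period $\ell$.

If $\alpha$ has period $\ell^t$, then $\ell^{t-1}\alpha$ is split by an extension of $E$ of degree dividing $\ell^{\ell^{m+1}-1}$. Over this extension the period of $\alpha$ divides $\ell^{t-1}$, and one concludes by induction on $t$.
\end{proof}

\begin{remark}
Much better exponents are known in small dimension: see Saltman \cite{Sal} for $m=1$, and Antieau, Auel, Ingalls, Krashen and Lieblich \cite{AAIKL} for $m=2$. For $\ell=2$, a bound in every dimension follows from Leep's computation of the $u$-invariant \cite{Leep}. For odd $\ell$ and $m\geq3$ we know of no earlier bound.
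\end{remark}

\section{Comparison with earlier work, and the prime $p$}

\subsection{}
Lang \cite{Lang} used the homogeneous equations of Lemma \ref{digits} to show that the maximal unramified extension of $K$ is $C_1$. There the residue field is algebraically closed and only the number of equations matters. Euler characteristics of coherent sheaves were used to bound indices by Esnault, Levine and Wittenberg \cite{ELW}, and Wittenberg \cite{Wit} applied them to the properties of Kato and Kuzumaki. What section \ref{sballs} adds is that the two methods can be combined, because Lemma \ref{finite} sees only the $\ell$-parts of the degrees. For quadratic forms and odd $p$, this gives a short proof of the existence of zeros in odd degree, which Leep \cite{Leep} derived from \cite{HB}.

\subsection{}
For Henselian fields with algebraically closed residue field, the index is related to cobordism in \cite{ELW}, where Gabber's theorem also appears. Theorem \ref{obstruction} is a counterpart for finite residue fields, with the ideal $(\ell)$ replaced by $(\ell,v_1)$. The same ideal governs actions of $(\ZZ/\ell)^2$ without fixed points in topology, by work going back to Conner and Floyd \cite{CF} and tom Dieck \cite{tD}, and this analogy suggested the statement. Here the two factors correspond to Frobenius and to inertia.

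\subsection{}
The hypothesis $\ell\neq p$ is used in two places. In section \ref{sballs} it makes the exponent $p^a$ of Lemma \ref{digits} harmless. In section \ref{sgenus} it allows the use of Gabber's theorem. Case 1 of the proof of Theorem \ref{obstruction} is valid for all $\ell$, and it needs no normal crossings condition. Hence the part of property $C_2^0$ that we leave open, the factor $p$ in the index when $p$ divides $d$, would follow from the existence of regular projective models for smooth hypersurfaces of degree $d$ and dimension $d_p^2-1$.

\begin{thebibliography}{99}

\bibitem{AAIKL} B.~Antieau, A.~Auel, C.~Ingalls, D.~Krashen and M.~Lieblich, \emph{Period-index bounds for arithmetic threefolds}, Invent. Math. \textbf{216} (2019).

\bibitem{ArK} G.~I. Arkhipov and A.~A. Karatsuba, \emph{Local representation of zero by a form}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{45} (1981).

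\bibitem{AK} J.~Ax and S.~Kochen, \emph{Diophantine problems over local fields I}, Amer. J. Math. \textbf{87} (1965).

\bibitem{BDLD} J.~Becker, J.~Denef, L.~Lipshitz and L.~van den Dries, \emph{Ultraproducts and approximation in local rings I}, Invent. Math. \textbf{51} (1979).

\bibitem{CL} R.~Cluckers and F.~Loeser, \emph{$b$-minimality}, J. Math. Log. \textbf{7} (2007).

\bibitem{Cohen} P.~J. Cohen, \emph{Decision procedures for real and $p$-adic fields}, Comm. Pure Appl. Math. \textbf{22} (1969).

\bibitem{CF} P.~E. Conner and E.~E. Floyd, \emph{Differentiable periodic maps}, Springer, 1964.

\bibitem{tD} T.~tom Dieck, \emph{Actions of finite abelian $p$-groups without stationary points}, Topology \textbf{9} (1970).

\bibitem{ELW} H.~Esnault, M.~Levine and O.~Wittenberg, \emph{Index of varieties over Henselian fields and Euler characteristics of coherent sheaves}, J. Algebraic Geom. \textbf{24} (2015).

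\bibitem{Ful} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{Hat} A.~Hattori, \emph{Integral characteristic numbers for weakly almost complex manifolds}, Topology \textbf{5} (1966).

\bibitem{HB} D.~R. Heath-Brown, \emph{Zeros of systems of $\mathfrak p$-adic quadratic forms}, Compos. Math. \textbf{146} (2010).

\bibitem{IT} L.~Illusie and M.~Temkin, \emph{Expos\'e X. Gabber's modification theorem (log smooth case)}, Ast\'erisque \textbf{363--364} (2014).

\bibitem{KK} K.~Kato and T.~Kuzumaki, \emph{The dimension of fields and algebraic $K$-theory}, J. Number Theory \textbf{24} (1986).

\bibitem{Lang} S.~Lang, \emph{On quasi algebraic closure}, Ann. of Math. \textbf{55} (1952).

\bibitem{LW} S.~Lang and A.~Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954).

\bibitem{Leep} D.~B. Leep, \emph{The $u$-invariant of $p$-adic function fields}, J. Reine Angew. Math. \textbf{679} (2013).

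\bibitem{LM} M.~Levine and F.~Morel, \emph{Algebraic cobordism}, Springer, 2007.

\bibitem{Mat} E.~Matzri, \emph{Symbol length in the Brauer group of a field}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem{MB} L.~Moret-Bailly, \emph{An extension of Greenberg's theorem to general valuation rings}, Manuscripta Math. \textbf{139} (2012).

\bibitem{Nag} M.~Nagata, \emph{Note on a paper of Lang concerning quasi algebraic closure}, Mem. Coll. Sci. Univ. Kyoto Ser. A Math. \textbf{30} (1957).

\bibitem{Rav} D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

\bibitem{Sal} D.~J. Saltman, \emph{Division algebras over $p$-adic curves}, J. Ramanujan Math. Soc. \textbf{12} (1997).

\bibitem{Serre} J.-P. Serre, \emph{Local fields}, Springer, 1979.

\bibitem{Sto} R.~E. Stong, \emph{Relations among characteristic numbers I}, Topology \textbf{4} (1965).

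\bibitem{Ter} G.~Terjanian, \emph{Un contre-exemple \`a une conjecture d'Artin}, C. R. Acad. Sci. Paris \textbf{262} (1966).

\bibitem{Wit} O.~Wittenberg, \emph{Sur une conjecture de Kato et Kuzumaki concernant les hypersurfaces de Fano}, Duke Math. J. \textbf{164} (2015).

\end{thebibliography}

\end{document}
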